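# On the number of lattice animals with a given number of vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A long-standing conjecture asserts that the number of lattice animals of size $n$ is asymptotic to $An^{-\theta}\lambda^n$, whether size is measured in edges or in vertices, with $\theta$ depending only on the dimension. We disprove it for animals counted by vertices. On $\mathbb Z^d$ for every $d\ge 9$, and on spread-out lattices in every dimension $d\geq 2$, their number is $\lambda^n\exp(-\Theta(n^{(d-1)/d}))$ and a typical animal has positive density. It follows that their generating function is not D-finite.

We also determine the asymptotic location, as $d\to\infty$, of the collapse of self-attracting site animals.

## 1 Introduction

We show that one of the standard families of lattice animals does not belong to the universality class of branched polymers. Its members are compact droplets, and their number has a correction of surface order. The proof combines a probabilistic bound on the number of cutsets with an entropy argument.

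### 1.1 Lattice animals

A *(bond) animal* is a finite, non-empty, connected subgraph of a lattice $G$. A *site animal* is an animal that is an induced subgraph, and a *lattice tree* is an animal without cycles. Each of these families can be enumerated, up to translation, by edges or by vertices. It is believed that in every case the number of members of size $n$ is asymptotic to
$$A\,n^{-\theta}\lambda^n, \tag{1}$$
where $\theta$ depends only on the dimension $d$. The conjecture is stated in this generality by Madras [19, Section 1]; see also [25], and [20] for a recent account.

The predictions go back to Lubensky & Isaacson [17] and Parisi & Sourlas [22]. For $d>8$ they say that $\theta=5/2$ and that a typical animal has radius of order $n^{1/4}$. Hara & Slade [15] confirmed this for lattice trees in high dimensions. Mean-field behaviour is also known for animals counted by edges, by Fitzner & van der Hofstad [8] for all $d\ge17$. The general upper bound is due to Madras [18] and has the form $Cn^{-(d-1)/d}\lambda^n$.

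Let $a_n=a_n(G)$ be the number of animals with $n$ vertices, up to translation, and let $\lambda=\lim a_n^{1/n}$. Besides the hypercubic lattice $\mathbb Z^d$ we consider the *spread-out lattice* $\mathbb Z^d_{(R)}$, in which $x,x'\in\mathbb Z^d$ are adjacent if $0<\|x-x'\|_\infty\le R$. Our main result is that (1) fails for $a_n$.

**Theorem 1.1.** *Let $G=\mathbb Z^d$ with $d\ge9$, or let $G=\mathbb Z^d_{(R)}$ with $d\ge2$ and $R\ge R_0(d)$. There are $c,C>0$ such that for all large $n$,*
$$\lambda^n e^{-Cn^{(d-1)/d}}\le a_n\le\lambda^n e^{-cn^{(d-1)/d}}.$$
*Moreover, let $V$ be the vertex set of a uniformly random animal with $n$ vertices, and let $X$ be a uniformly random element of $V$. Then for every $v\in\mathbb Z^d$,*
$$\mathbb P(X+v\in V)\ge 0.9-C\|v\|_1n^{-1/d}.$$

Thus the conjecture fails on $\mathbb Z^d$ throughout the predicted mean-field range $d>8$, and it fails on some lattice in every dimension $d\geq 2$. The second assertion says that the animal fills most of a ball of radius of order $n^{1/d}$ around a typical vertex. We make no claim against (1) for trees, for unweighted site animals, or for animals counted by edges.

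**Corollary 1.2.** *For $G$ as in Theorem 1.1, the series $\sum_n a_nz^n$ is not D-finite.*

### 1.2 Collapse

The mechanism behind Theorem 1.1 is *collapse*, which is usually studied by adding an attraction. Let $\operatorname{ed}(W)$ be the number of edges of $G$ with both ends in $W$. Given $y>0$ and $\tau\in[0,1]$, give a subgraph $M$ with vertex set $W$ the weight
$$w(M)=y^{|E(M)|}\,\tau^{\operatorname{ed}(W)-|E(M)|},\qquad\text{and put }\ \beta:=\log(y+\tau).$$
The choice $y=\tau=1$ counts animals, and $\tau=0$ (with $0^0=1$) gives site animals with weight $e^{\beta}$ per edge.

Such models were studied by Madras et al. [21], and are expected to be compact when the attraction is strong. The closest rigorous precedent that we know concerns a curve of parameters with $\tau>1$. There the weights are those of finite clusters in supercritical percolation, and the surface-order correction is due to Aizenman, Delyon & Souillard and to Kesten & Zhang (see [13, Section 8.6]).

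We will give an explicit sufficient condition for collapse (Theorem 4.1). For site animals it is asymptotically sharp.

**Theorem 1.3.** *Let $\varepsilon\in(0,1)$ and $d\ge d_0(\varepsilon)$. Choose a site animal of $\mathbb Z^d$ with $n$ vertices with probability proportional to $e^{\beta\operatorname{ed}(V)}$, where $V$ is its vertex set. The following hold for all large $n$.*

1. *If $\beta\ge(1+\varepsilon)\frac{\log d}{d}$, then the partition function is $\lambda(\beta)^n\exp(-\Theta(n^{(d-1)/d}))$, and the expected average degree is at least $2d-\varepsilon$.*
2. *If $0\le\beta\le(1-\varepsilon)\frac{\log d}d$, then the expected average degree is at most $\varepsilon d$.*

### 1.3 Surface vs. volume

A large box of volume $n$ has roughly $2^{dn}$ connected spanning subgraphs, whereas there are only about $(2de)^n$ trees. This elementary comparison shows that typical animals are locally dense when $d$ is large. It does not rule out a tree-like necklace of dense pieces. To do that we must show that every unit of boundary has a cost, measured against a growth rate $\lambda$ whose value is unknown.

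We do this in two steps. First we bound the number of possible boundaries by realising them as disjoint events. Georgakopoulos & Panagiotis [12, Section 4] count interfaces in this way using percolation, following Hammond [14]; see also [6]. We use the Ising model instead. The earlier counts of Lebowitz & Mazel [16] and Balister & Bollobás [1] have constants that are too large for our purposes.

Next we drop independent copies of a random animal onto a box, so that they overlap like fallen leaves. This is Matheron's *dead leaves model* (see [3]). In the resulting mosaic the boundaries of the copies have largely disappeared, while Shearer's inequality shows that the entropy of their interiors is retained. Comparing the mosaic with $\lambda$ gives the cost of the boundary. No cluster expansion is needed.

### 1.4 Structure

Section 2 collects notation and the standard results that we use. In Section 3 we count boundaries. Section 4 states our criterion for collapse and prepares the leaves, and Section 5 builds the mosaic and proves the criterion. The results above are deduced in Section 6, and we close with some questions.

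## 2 Definitions and preliminaries

### 2.1 Lattices and animals

Throughout, $d\ge2$ and $G$ is $\mathbb Z^d$ or $\mathbb Z^d_{(R)}$; in the former case we put $R=1$. Connectedness and adjacency refer to $G$. We order the vertices lexicographically. Let $S$ be the set of neighbours of $0$ that are larger than $0$, and let $k=|S|$.

We write $\partial W$ for the set of edges with exactly one end in $W$. For finite $W$ we have
$$\operatorname{ed}(W)=k|W|-\tfrac12|\partial W|\qquad\text{and}\qquad|\partial W|\ge|W|^{(d-1)/d},\tag{2}$$
the latter by the Loomis–Whitney inequality.

Fix $y>0$ and $\tau\in[0,1]$. Let $Z_n$ be the total weight of the animals with $n$ vertices whose first vertex is $0$. Given two animals, translate the second so that its first vertex is the last vertex of the first plus $\max S$. Exactly one edge of $G$ then joins them, and adding it shows that $Z_{n+n'}\ge yZ_nZ_{n'}$. Since $Z_n$ grows at most exponentially, Fekete's lemma gives
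$$\lambda:=\lim_n Z_n^{1/n}<\infty\qquad\text{and}\qquad yZ_n\le\lambda^n.\tag{3}$$

Let $p=y/(y+\tau)$, so that $1-p\le e^{-\beta}$. The weight $w(M)$ equals $e^{\beta\operatorname{ed}(W)}$ times the probability that bond percolation with parameter $p$ on the induced subgraph $G[W]$ produces $M$. Let $Q(W)$ be the probability that this percolation is connected.

From now on $A$ denotes a random animal with $n$ vertices and first vertex $0$, chosen with probability $w(A)/Z_n$, and $V$ is its vertex set. Then $V$ has law $e^{\beta\operatorname{ed}(V)}Q(V)/Z_n$. Given $V$, the edges of $A$ form a percolation conditioned to be connected. Writing $H$ for Shannon entropy, we have
$$\log Z_n=H(V)+\beta\,\mathbb E\operatorname{ed}(V)-D,\qquad\text{where }D:=-\mathbb E\log Q(V)\ge0.\tag{4}$$

### 2.2 Entropy

*Gibbs' inequality* says that $H(Y)+\mathbb E\log f(Y)\le\log\sum_x f(x)$ for every $f\ge0$. We write $\operatorname{KL}$ for relative entropy. We need Shearer's inequality [5] in the following two forms.

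**Lemma 2.1.** *Let $Y=(Y_j)$ be a finite family of random bits, let $U$ be an independent random set of indices, and let $\nu$ be a product measure.*

1. *If $\mathbb P(j\in U)\ge q$ for every $j$, then $H(Y_U\mid U)\ge qH(Y)$.*
2. *If $\mathbb P(j\in U)\le q$ for every $j$, then $\mathbb E_U\operatorname{KL}(Y_U\|\nu_U)\le q\operatorname{KL}(Y\|\nu)$.*

*Proof.* Expand both sides by the chain rule. For $j\in U$, compare conditioning on the earlier indices in $U$ with conditioning on all earlier indices. The latter gives a smaller entropy and a larger relative entropy. Now average over $U$. ∎

### 2.3 The Ising model

Let $d\ge3$ and $J>0$. Let $\mu$ be the plus state of the Ising model on $\mathbb Z^d$, with formal weight $\exp(J\sum_{xx'}\sigma_x\sigma_{x'})$. Put $m=\mu(\sigma_0)$ and $K=2dJ$. Let $g(x,x')$ be the Green function of simple random walk, and let $g=g(0,0)$. We use the Gibbs property and the FKG inequality [9], together with the following facts.

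**Theorem 2.2.**

1. *(See [13, 9] for background and [4] for the result.) The probability that $0$ lies in an infinite cluster of plus spins is at least $m$.*
2. *(Gaussian domination [10].) For every finitely supported $f:\mathbb Z^d\to\mathbb R$,*
$$\mu\Big(\exp\sum_xf_x(\sigma_x-m)\Big)\le\exp\Big(\frac1{2K}\sum_{x,x'}f_xf_{x'}\,g(x,x')\Big).$$

The second statement is usually given on a torus, with $m$ replaced by the empirical magnetisation. The form above follows by adding a field $h>0$, under which the empirical magnetisation concentrates, letting the torus grow, and then letting $h\downarrow0$.

We have $g=(2\pi)^{-d}\int_{[-\pi,\pi]^d}(1-\frac1d\sum_j\cos\phi_j)^{-1}d\phi$. By Jensen's inequality this is non-increasing in $d$. It tends to $1$ as $d\to\infty$, and equals $1.0786\ldots$ for $d=8$ [7, Section 5.9]. Hence
$$g<1.08\quad\text{for all }d\ge8.\tag{5}$$

## 3 Counting solids

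A *solid* is a finite, non-empty, connected set of vertices whose complement is connected. Let $\mathcal S_0$ be the set of solids with first vertex $0$. For $t>0$ define
$$\Sigma(t):=\sum_{\text{solids }\gamma\ni0}e^{-t|\partial\gamma|}=\sum_{\gamma\in\mathcal S_0}|\gamma|\,e^{-t|\partial\gamma|}.$$
In this section we bound $\Sigma(t)$.

The *basic cycles* of $G$ are its unit squares and its triangles. They generate the cycle space, because a long edge can be replaced by a monotone nearest-neighbour path using triangles. The next lemma is the parity argument of Timár [24], in the form used in [12, Section 3].

**Lemma 3.1.** *Let $\gamma$ be a solid, and let $O$ be the set of vertices outside $\gamma$ with a neighbour in $\gamma$. For every partition of $O$ into non-empty sets $O_1,O_2$, some subpath of a basic cycle avoids $\gamma$ and joins $O_1$ to $O_2$.*

*Proof.* Let $F$ be the set of edges from $\gamma$ to $O_1$. Since $\gamma$ and its complement are connected, some cycle meets $\partial\gamma$ in one edge of $F$ and one edge outside $F$. Writing it as a sum of basic cycles, we find a basic cycle with an odd number of edges in $F$. The part of this cycle outside $\gamma$ consists of paths, each delimited by two edges of $\partial\gamma$. For one of these paths, exactly one of the two edges is in $F$. ∎

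**Proposition 3.2.** *Let $G=\mathbb Z^d$ with $d\ge3$, and let $J$ be such that $m>0$. If $t\ge2J+3\log\frac2{1+m}$, then $\Sigma(t)\le(1-m)/m$.*

*Proof.* Let $\gamma\ni0$ be a solid. Let $O$ be as above, and let $I$ be the set of vertices of $\gamma$ with a neighbour in $O$. A subpath of a square that avoids $\gamma$, and whose square meets $\gamma$, has at most three vertices. So the paths found in Lemma 3.1 yield a connected set $O'\supseteq O$, disjoint from $\gamma$, with $|O'|\le2|O|$. Thus $|I\cup O'|\le3|\partial\gamma|$.

Let $F_\gamma$ be the event that all spins in $I\cup O'$ are plus, and that some infinite plus path starts in $O$ and avoids $\gamma$. Such a path exists whenever $0$ lies in an infinite plus cluster. By FKG and Theorem 2.2,
$$\mu(F_\gamma)\ge m\Big(\frac{1+m}2\Big)^{3|\partial\gamma|}.$$
Let $F'_\gamma$ be obtained from $F_\gamma$ by reversing all spins in $\gamma$. By the Gibbs property,
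$$\mu(F'_\gamma)=e^{-2J|\partial\gamma|}\mu(F_\gamma)\ge me^{-t|\partial\gamma|}.$$

Let $\mathcal C$ be the union of the infinite plus clusters. On $F'_\gamma$ we have $O\subseteq\mathcal C$. We also have $\gamma\cap\mathcal C=\emptyset$, since all spins in $I$ are minus. Hence $\gamma$ is the component of $0$ in the complement of $\mathcal C$. The events $F'_\gamma$ are therefore disjoint, and each implies $0\notin\mathcal C$. Summing over $\gamma$ gives $m\Sigma(t)\le1-m$. ∎

To apply this we need $m$ to be close to $1$. The following mean-field bounds are of the kind used by Biskup & Chayes [2].

**Lemma 3.3.** *We have $m^2\ge1-g/K$ and $m\ge\tanh\big(K(m+1-g)\big)$.*

*Proof.* For the first bound, apply Gaussian domination to a small multiple of the indicator of $0$, and compare second-order terms.

For the second, let $Y$ be the sum of the spins adjacent to $0$. The sum of $g(x,x')$ over all ordered pairs of neighbours of $0$ is $(2d)^2(g-1)$. Gaussian domination therefore gives $\mu(e^{-2JY})\le e^{-2K(m+1-g)}$. By the Gibbs property and FKG,
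$$\frac{1-m}2=\mu\big(1_{\{\sigma_0=1\}}e^{-2JY}\big)\le\frac{1+m}2\,e^{-2K(m+1-g)},$$
which rearranges to the claim. ∎

**Corollary 3.4.** *Let $G=\mathbb Z^d$.*

1. *For every $d\ge9$ we have $\Sigma(0.313)<0.031$.*
2. *For fixed $\varepsilon>0$ we have $\Sigma\big((1+\varepsilon)\frac{\log d}{2d}\big)=o(1/d)$ as $d\to\infty$.*

*Proof.* For the first part take $J=2/15$, so that $K\ge2.4$. Lemma 3.3 and (5) give $m^2\ge0.55$, so $m>0.74$. Applying $m\ge\tanh(2.4(m-0.08))$ three times gives successively
$$m>\tanh1.584>0.919,\qquad m>\tanh2.0136>0.964,\qquad m>\tanh2.1216>0.97.$$
Now $\frac4{15}+3\log\frac2{1.97}<0.313$ and $\frac{0.03}{0.97}<0.031$, so Proposition 3.2 applies.

For the second part take $J=(1+\frac\varepsilon2)\frac{\log d}{4d}$. Then $K\to\infty$ and $g\to1$, so $m\to1$ by the first bound of Lemma 3.3. The second bound gives $1-m\le2e^{-2K(1-o(1))}=o(1/d)$. Again Proposition 3.2 applies. ∎

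For spread-out lattices a crude count suffices.

**Proposition 3.5.** *Let $G=\mathbb Z^d_{(R)}$. For fixed $d\ge2$ and $t>0$, we have $\Sigma(t)\to0$ as $R\to\infty$.*

*Proof.* Tile $\mathbb Z^d$ by blocks of side $\lfloor R/2\rfloor$, each containing $N$ vertices. Any two vertices in the same block, or in blocks sharing a face, are adjacent. Given $\gamma\in\mathcal S_0$, call a block *active* if the union of it and its $2d$ neighbouring blocks meets both $\gamma$ and its complement. The block containing $0$ is active.

An inactive block and its neighbours lie entirely inside, or entirely outside, $\gamma$. Hence $\gamma$ is determined by the set of active blocks and by its intersections with them.

For an active block $b$, put $j_b=\min(|b\cap\gamma|,|b\setminus\gamma|)$. At least $\max(j_b,1)N/2$ edges of $\partial\gamma$ have an end in $b$. Thus
$$|\partial\gamma|\ge\frac N4\sum_{b\text{ active}}\max(j_b,1).$$

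Every active block is within $\ell^\infty$-distance $R$ of $O$. Every vertex of $O$ is within distance $R$ of an active block, as one sees by following a monotone nearest-neighbour path to a neighbour in $\gamma$. By Lemma 3.1, the active blocks are therefore connected by steps of length $O(R)$. So there are at most $C_d^{\,a}$ possible sets of $a$ active blocks, where $C_d$ does not depend on $R$.

Finally, $|\gamma|\le|\partial\gamma|^2\le C_te^{t|\partial\gamma|/2}$ by (2). Consequently
$$\Sigma(t)\le C_t\sum_{a\ge1}\Big(2C_d\sum_{j\ge0}N^je^{-t\max(j,1)N/8}\Big)^a,$$
which tends to $0$ as $N\to\infty$. ∎

## 4 A criterion for collapse

Put $\kappa=d$ if $G=\mathbb Z^d$, and $\kappa=1$ if $G=\mathbb Z^d_{(R)}$.

**Theorem 4.1.** *Let $\beta>0$ and $t>0$. Put $\Sigma=\Sigma(t)$ and $\delta=\Sigma-\log(1-e^{-\beta k})$. Suppose that $e\Sigma\le\frac12$ and*
$$t<\tfrac12(1-e\Sigma)(\beta-\delta/\kappa).\tag{6}$$
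*Then there are $c,C>0$ such that for all large $n$,*
$$\lambda^ne^{-Cn^{(d-1)/d}}\le Z_n\le\lambda^ne^{-cn^{(d-1)/d}}.$$
*Moreover, if $X$ is a uniformly random element of $V$, then for every $v\in\mathbb Z^d$,*
$$\mathbb P(X+v\notin V)\le\frac{e\Sigma}{1-e\Sigma}+C\|v\|_1n^{-1/d}.$$

We assume these hypotheses until the end of Section 5. In particular $t<\beta/2$. Constants may depend on $G,y,\tau,t$, but not on $n$ or on the side $L$ of the boxes used below.

A *hole* of a finite connected set $\Lambda$ is a finite component of its complement. The *hull* $\overline\Lambda$ is the union of $\Lambda$ with its holes. The hull and the holes are solids, and their edge boundaries partition $\partial\Lambda$.

**Lemma 4.2.** *Let $\Lambda$ be a random finite connected set with first vertex $0$, taking finitely many values. For $\gamma\in\mathcal S_0$, let $N_\gamma$ be the expected number of holes of $\Lambda$ that are translates of $\gamma$. Let $r_\gamma\ge0$ have finite sum $r$, with $r_\gamma>0$ whenever $N_\gamma>0$. Then*
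$$H(\Lambda)\le t\,\mathbb E|\partial\overline\Lambda|+\sum_\gamma N_\gamma\log\frac1{r_\gamma}+r\,\mathbb E|\Lambda|.$$

*Proof.* Fix a hull, and scan its vertices in order, skipping those in holes that have already been declared. At a scanned vertex $x$, declare the hole $\gamma+x+e_1$ with probability $r_\gamma/(1+r)$, and declare nothing with probability $1/(1+r)$.

If $x'$ is the first vertex of a hole of $\Lambda$, then $x'-e_1$ lies in $\Lambda$ and precedes the whole hole. So a given set $\Lambda$ with this hull is produced by scanning exactly the vertices of $\Lambda$. This happens with probability $(1+r)^{-|\Lambda|}\prod r_\gamma$, the product being over its holes. Hence
$$\sum_\Lambda e^{-t|\partial\overline\Lambda|}(1+r)^{-|\Lambda|}\prod r_\gamma\le\sum_{\gamma\in\mathcal S_0}e^{-t|\partial\gamma|}\le1,$$
and Gibbs' inequality gives the claim. ∎

Our first application gives estimates of volume order.

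**Lemma 4.3.** *We have $\log\lambda\le\beta k+\Sigma$ and $(\beta/2-t)\,\mathbb E|\partial V|+D\le(\delta+o(1))n$.*

*Proof.* Lemma 4.2 with $r_\gamma=e^{-t|\partial\gamma|}$ gives $H(V)\le t\,\mathbb E|\partial V|+\Sigma n$. By (2) and (4),
$$\log Z_n\le(\beta k+\Sigma)n-(\beta/2-t)\,\mathbb E|\partial V|-D.$$
It remains to show that $\log\lambda\ge\beta k+\log(1-e^{-\beta k})$.

Percolation on a box of side $L$ is connected if every vertex but the first has an open edge to an earlier vertex. These events are independent. All but $O(L^{d-1})$ of them have probability $1-(1-p)^k\ge1-e^{-\beta k}$, and the others have probability at least $p$. The box spans $kL^d-O(L^{d-1})$ edges, so the bound follows by letting $L\to\infty$. ∎

The term $\Sigma n$ above pays for locating the holes, and it would swamp any effect of surface order. We remove it by filling those holes that are too rare to pay for their own description.

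**Lemma 4.4.** *There is a rule for filling some of the holes of $V$ such that the resulting set $\Lambda$ satisfies*
$$n\le\mathbb E|\Lambda|\le\frac n{1-e\Sigma}\qquad\text{and}\qquad H(\Lambda)\le t\,\mathbb E|\partial\Lambda|.$$
*Up to translation, the law of $\Lambda$ is invariant under permutations of the coordinates.*

*Proof.* Let $\mathcal N=n/(1-e\Sigma)$, and let $N_\gamma$ be the expected number of holes of $V$ that are translates of $\gamma$. Fill all such holes if $N_\gamma<e\,\mathcal Ne^{-t|\partial\gamma|}$, and none of them otherwise. This rule is symmetric, and
$$\mathbb E|\Lambda|\le n+e\,\mathcal N\Sigma=\mathcal N.$$
Apply Lemma 4.2 with $r_\gamma=N_\gamma/\mathcal N$ for the unfilled shapes, and $r_\gamma=0$ for the others. Summing over the unfilled shapes,
$$H(\Lambda)\le t\,\mathbb E|\partial\overline\Lambda|+\sum_\gamma N_\gamma\log\frac{e\,\mathcal N}{N_\gamma}\le t\,\mathbb E|\partial\overline\Lambda|+t\sum_\gamma N_\gamma|\partial\gamma|=t\,\mathbb E|\partial\Lambda|.\qquad∎$$

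We fix this $\Lambda$ from now on. Its first vertex is $0$, and since we only filled whole holes,
$$\text{every vertex of }\Lambda\text{ with a neighbour outside }\Lambda\text{ lies in }V.\tag{7}$$

## 5 The mosaic

Put $\ell=\mathbb E|\Lambda|$ and $\rho=n/\ell$, so that $\rho\ge1-e\Sigma\geq\frac12$. Define
$$\eta_n:=\frac\rho2\Big(\beta-\frac D{\kappa n}\Big)-t.$$
Lemma 4.3 and (6) give
$$\liminf_n\eta_n>0.\tag{8}$$

Let $B=\{1,\dots,L\}^d$. A component of a subgraph of $G[B]$ is *interior* if none of its vertices has a neighbour outside $B$. The following lemma is the heart of the proof.

**Lemma 5.1.** *For all $n$ and $L$ there is a random subgraph $M$ of $G[B]$, with vertex set $W$, such that:*

1. *$\mathbb E|W|=\rho|B|$;*
2. *every interior component of $M$ has at least $n$ vertices, and their expected number is at most $|B|/\ell$;*
3. *$\displaystyle H(M)+\mathbb E\log w(M)\ge\frac{|B|}\ell\Big(\log Z_n+\eta_n\mathbb E|\partial\Lambda|\Big)-CL^{d-1}$.*

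*Proof.* Let $(A_i,V_i,\Lambda_i)_{i\ge1}$ be independent copies of $(A,V,\Lambda)$. Choose a finite set $T\subset\mathbb Z^d$ with $|T|\ge2\ell$, containing $x-v$ for every $x\in B$ and every vertex $v$ of every possible $\Lambda$. Let $z_1,z_2,\dots$ be independent and uniform in $T$. The $i$th *leaf* is $\Lambda_i+z_i$. It covers any given $x\in B$ with probability $\alpha:=\ell/|T|$.

Let $i(x)$ be the index of the first leaf covering $x$, and put
$$W=\{x\in B:\ x\in V_{i(x)}+z_{i(x)}\}.$$
Then $\mathbb P(x\in W)=\rho$, which proves (1) of the lemma.

Let $\xi_i$ be the bond configuration on $G$ that agrees with $A_i$ on the edges spanned by $V_i$, and is an independent percolation with parameter $p$ elsewhere. Give the edge $xx'$ of $G[B]$ the state that it has in $\xi_i+z_i$, where $i=\max(i(x),i(x'))$. Call the resulting configuration $\xi$. Let $M$ consist of $W$ and the $\xi$-open edges spanned by $W$.

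*Components.* Let $\Gamma$ be an interior component, and let $i$ be the minimum of $i(x)$ over $x\in\Gamma$. Take $x\in\Gamma$ with $i(x)=i$, and an edge $xx'$ of $A_i+z_i$. Then $x'\in B$ and $i(x')\le i$, so this edge is $\xi$-open.

Suppose that $j:=i(x')<i$. The $j$th leaf covers $x'$ but not $x$, so $x'\in W$ by (7). Then $x'\in\Gamma$, contradicting the choice of $i$. Hence $i(x')=i$, and so $x'\in W$ and $x'\in\Gamma$.

As $A_i$ is connected, $\Gamma$ contains $V_i+z_i$. In particular $z_i\in B$ and $i(z_i)=i$. Different components give different indices, and the expected number of such indices is
$$\sum_{i\geq1}\frac{|B|}{|T|}(1-\alpha)^{i-1}=\frac{|B|}{\ell}.$$
This proves (2) of the lemma. For (3) we estimate three quantities.

*Entropy of the vertices.* Let $U_i$ be the set of $v\in\Lambda_i$ such that $v+z_i\in B$ and $i(v+z_i)=i$. Given all the $\Lambda_j$ and $z_j$, the sets $V_i\cap U_i$ are independent, and together they carry the same information as $W$. Given $\Lambda_i$, the set $U_i$ is independent of $V_i$, and contains each $v\in\Lambda_i$ with probability $\frac{|B|}{|T|}(1-\alpha)^{i-1}$. Applying Lemma 2.1 and summing over $i$, we obtain
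$$H(W)\ge\frac{|B|}\ell H(V\mid\Lambda).\tag{9}$$

*Number of spanned edges.* For $u\in S$ put
$$s_u=\frac1\ell\,\mathbb E\big|\{v\in\Lambda:v+u\notin\Lambda\}\big|,\qquad b_u=\frac1\ell\,\mathbb E\big|\{v\in V:v+u\in V\}\big|.$$
Replacing $u$ by $-u$ does not change $s_u$. Hence $\sum_us_u=\mathbb E|\partial\Lambda|/(2\ell)$, while $\sum_ub_u=\mathbb E\operatorname{ed}(V)/\ell$. By (7) we have $b_u\le\rho-s_u$.

Let $x,x+u\in B$. A given leaf covers at least one of these two vertices with probability $\alpha(1+s_u)$, and exactly one with probability $2\alpha s_u$. Both vertices belong to its animal with probability $\alpha b_u$.

Consider the first leaf that covers at least one of them. If it covers exactly one, then that vertex is in $W$ by (7). The other vertex is decided by later leaves, and is in $W$ with conditional probability $\rho$. Therefore
$$\mathbb P(x,x+u\in W)=\frac{b_u+2s_u\rho}{1+s_u}\ge b_u+s_u\rho,$$
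where the inequality holds because $\rho-b_u\ge s_u\ge s_u\rho$. Summing over the edges of $G[B]$ gives
$$\mathbb E\operatorname{ed}(W)\ge\frac{|B|}\ell\Big(\mathbb E\operatorname{ed}(V)+\frac\rho2\,\mathbb E|\partial\Lambda|\Big)-CL^{d-1}.\tag{10}$$

*Entropy of the edges.* Let $s=\max_us_u$. For $G=\mathbb Z^d$ the $s_u$ are all equal, by symmetry. So for both kinds of lattice,
$$s\le\frac{\mathbb E|\partial\Lambda|}{2\kappa\ell}.\tag{11}$$

Given all the $V_j$ and $z_j$, the $\xi_i$ are independent. The relative entropy of $\xi_i$ with respect to percolation is $-\log Q(V_i)$, and only the edges spanned by $V_i$ contribute to it. Such an edge is used in $\xi$ exactly when its translate lies in $B$ and the earlier leaves do not cover both of its ends. Given $V_i$, this event is independent of $\xi_i$, and has probability at most
$$q_i:=\frac{|B|}{|T|}\Big(2(1-\alpha)^{i-1}-(1-\alpha-\alpha s)^{i-1}\Big).$$
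We have $\sum_iq_i=\frac{|B|}\ell\big(2-\frac1{1+s}\big)\le\frac{|B|}\ell(1+s)$.

By Lemma 2.1, the conditional law of $\xi$ given all the $V_j$ and $z_j$ has expected relative entropy at most $\frac{|B|}\ell(1+s)D$ with respect to percolation. Let $D_M$ be the expected relative entropy of $E(M)$ given $W$, with respect to percolation on $G[W]$. Relative entropy is convex and does not increase under restriction, so
$$D_M\le\frac{|B|}\ell(1+s)D.\tag{12}$$

*Conclusion.* By the definition of $w$,
$$H(M)+\mathbb E\log w(M)=H(W)+\beta\,\mathbb E\operatorname{ed}(W)-D_M.$$
Insert (9), (10) and (12). Since $H(V)=H(\Lambda)+H(V\mid\Lambda)$, equation (4) turns the result into the lower bound
$$\frac{|B|}\ell\Big(\log Z_n-H(\Lambda)+\frac{\beta\rho}2\,\mathbb E|\partial\Lambda|-sD\Big)-CL^{d-1}.$$
Lemma 4.4 and (11) now give (3) of the lemma. ∎

We use the lemma twice. Letting $L\to\infty$ gives the upper bound on $Z_n$, and letting $n\to\infty$ gives the lower bound.

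*Proof of Theorem 4.1.* We start with the upper bound. Write $\operatorname{comp}(M)$ for the number of components of $M$. Since $\tau\le1$, the weight of a subgraph is at most the product of the weights of its components. Assign each component to its first vertex. By (3), summing over all subgraphs of $G[B]$,
$$\sum_Mw(M)(\lambda e^{1/n})^{-|W|}n^{-2\operatorname{comp}(M)}\le\Big(1+\frac1{yn^2}\sum_{j\ge1}e^{-j/n}\Big)^{|B|}\le e^{|B|/(yn)}.$$
For the mosaic, Gibbs' inequality and Lemma 5.1 therefore give
$$H(M)+\mathbb E\log w(M)\le\rho|B|\Big(\log\lambda+\frac1n\Big)+2\log n\Big(\frac{|B|}\ell+CL^{d-1}\Big)+\frac{|B|}{yn}.$$
Compare this with the lower bound of Lemma 5.1, multiply by $\ell/|B|$, and let $L\to\infty$. As $\ell\le2n$, we obtain
$$\log Z_n+\eta_n\mathbb E|\partial\Lambda|\le n\log\lambda+2\log n+C.\tag{13}$$
By (2) we have $|\partial\Lambda|\ge n^{(d-1)/d}$. Together with (8), this proves the upper bound.

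For the lower bound, put $\Delta(j)=j\log\lambda-\log(yZ_j)$ and $\Delta(0)=0$. This function is non-negative and subadditive by Section 2.1. Fix $L$. Choose $n>|B|$ so large that $\eta_n\ge0$ and $\frac{|B|}\ell(n\log\lambda-\log Z_n)\le1$. The mosaic then has no interior components, and
$$H(M)+\mathbb E\log w(M)\ge\mathbb E|W|\log\lambda-CL^{d-1}.\tag{14}$$

Consider the shell $\{1-R,\dots,L+R\}^d\setminus B$, which is connected and has $h=O(L^{d-1})$ vertices. Add it to $M$, together with all edges from the shell to the shell or to $W$. This turns $M$ into an animal with $|W|+h$ vertices. The operation is injective up to translation, and changes the weight by a factor $e^{O(L^{d-1})}$. Applying Gibbs' inequality conditionally on $|W|$, we find
$$H(M)+\mathbb E\log w(M)\le\log(|B|+1)+\mathbb E\log Z_{|W|+h}+CL^{d-1}.$$
Together with (14) this gives $\mathbb E\Delta(|W|+h)\le CL^{d-1}$.

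Since $\mathbb E|W|\ge|B|/2$, we have $\mathbb P(|W|\ge|B|/4)\ge1/3$. Hence for every $L$ there is $j$ with
$$L^d/4\le j\le(L+2R)^d\qquad\text{and}\qquad\Delta(j)\le CL^{d-1}.$$
Now let $n$ be any large integer, and take $L=\lfloor n^{1/d}\rfloor-2R$. Then $n/5\le j\le n$ and $\Delta(n)\le Cn^{(d-1)/d}+\Delta(n-j)$. Iterating and summing a geometric series gives $\Delta(n)\le Cn^{(d-1)/d}$, which is the lower bound.

Finally, inserting the lower bound into (13) gives $\mathbb E|\partial\Lambda|\le Cn^{(d-1)/d}$. Following a lattice path from $0$ to $v$, we see that
$$\big|\{x\in V:x+v\notin V\}\big|\le|\Lambda\setminus V|+\|v\|_1|\partial\Lambda|.$$
Take expectations, divide by $n$, and apply Lemma 4.4. ∎

## 6 Proofs of the main results

*Proof of Theorem 1.1.* Take $y=\tau=1$, so that $Z_n=a_n$ and $\beta=\log2$.

Let $G=\mathbb Z^d$ with $d\ge9$, and take $t=0.313$. By Corollary 3.4 we have $\Sigma<0.031$. Hence $1-e\Sigma>0.915$ and $\delta<0.031-\log(1-2^{-9})<0.033$. The right-hand side of (6) exceeds
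$$\tfrac12\cdot0.915\cdot0.689>0.315>t.$$
Moreover $e\Sigma/(1-e\Sigma)<0.1$, so Theorem 4.1 gives both assertions.

For $G=\mathbb Z^d_{(R)}$ take $t=0.3$. By Proposition 3.5, both $\Sigma$ and $\delta$ tend to $0$ as $R\to\infty$. The right-hand side of (6) then tends to $\frac12\log2>0.3$, and Theorem 4.1 applies again. ∎

The next argument is the standard use of $G$-functions to exclude stretched exponentials, as in Garrabrant & Pak [11].

*Proof of Corollary 1.2.* Suppose that $f(z)=\sum a_nz^n$ is D-finite. Its coefficients are integers of exponential growth, so it is a $G$-function. By the theorem of André, Chudnovsky and Katz (see [23]), its minimal differential equation has only regular singular points, with rational exponents.

Thus, as $u=1-\lambda z\downarrow0$, the function $f$ is a finite sum of terms $u^q(\log u)^j\varphi(u)$, with $q$ rational, $j\geq 0$ an integer, and $\varphi$ holomorphic at $0$. Such a sum is either holomorphic at $0$ or has an unbounded derivative of some order. Theorem 1.1 shows that every derivative of $f$ is bounded on $[0,1/\lambda)$. Hence $f$ is holomorphic at $1/\lambda$, which contradicts Pringsheim's theorem. ∎

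*Proof of Theorem 1.3.* Take $\tau=0$ and $y=e^\beta$.

For the first part let $t=(1+\frac\varepsilon2)\frac{\log d}{2d}$. By Corollary 3.4, both $\Sigma$ and $\delta$ are $o(1/d)$, uniformly in $\beta\ge(1+\varepsilon)\frac{\log d}d$. So (6) holds for large $d$, and Theorem 4.1 applies. The average degree is $2d-|\partial V|/n$. By Lemma 4.3,
$$\limsup_n\frac{\mathbb E|\partial V|}n\le\frac\delta{\beta/2-t},$$
which tends to $0$ as $d\to\infty$.

For the second part put $\beta_+=(1+\frac{\varepsilon^2}4)\frac{\log d}d$. For large $d$ the hypotheses of Theorem 4.1 hold at $\beta_+$, by the argument above. So Lemma 4.3 gives $\log\lambda(\beta_+)\le\beta_+d+1$. Counting monotone paths gives $Z_n(\beta)\ge d^{n-1}$ for $\beta\ge0$. The function $\log Z_n$ is convex in $\beta$, with derivative $\mathbb E\operatorname{ed}(V)$. Hence for large $d$,
$$\limsup_n\frac{\mathbb E\operatorname{ed}(V)}n\le\frac{\log\lambda(\beta_+)-\log d}{\beta_+-\beta}\le\frac{\frac{\varepsilon^2}4\log d+1}{\varepsilon\log d/d}<\frac{\varepsilon d}2.$$
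The average degree is $2\operatorname{ed}(V)/n$, and the claim follows. ∎

## 7 Conclusion

We have seen that counting by vertices rewards cycles strongly enough to collapse an animal, once the degree of the lattice is large. Several questions remain.

The bound $d\ge9$ comes from our estimate of $\Sigma(t)$, and we do not expect it to be optimal. Since $2^d$ exceeds the upper bound $(2d-1)e$ on the growth rate of trees from $d=5$ onwards, it is natural to ask whether Theorem 1.1 holds on $\mathbb Z^d$ for all $d\ge5$. What happens for $d=4$? Does $n^{-(d-1)/d}\log(\lambda^n/a_n)$ converge, and is there a limiting shape?

Theorem 1.3 shows that the average degree of site animals changes abruptly near $\beta=\log d/d$. It does not show that $\lambda(\beta)$ is singular there. Is the transition of first order for every fixed large $d$?
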